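\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{cite}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\rd}{\mathrm d}
\newcommand{\vr}{\varrho}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stokes flow through a splash singularity]{Continuation of plane capillary Stokes flow through a splash singularity}
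\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quasistationary Stokes flow of a plane drop driven by surface tension is continued through a splash singularity. If the analytic boundary of the drop touches itself nondegenerately and with positive speed, then the flow goes on as a smooth solution on doubly connected domains. The neck formed at the contact does not obey the classical $t\log(1/t)$ law of viscous coalescence. Its width is of order $\sqrt{t/\log(1/t)}$, and the logarithm of its curvature is of order $1/\sqrt{t\log(1/t)}$. The constants in both laws are determined. No symmetry or smallness of the drop is assumed.
\end{abstract}

\subjclass[2020]{35R35; 76D07; 76D45; 30C20}
\keywords{Stokes flow; surface tension; splash singularity; coalescence; Schwarz function}

\maketitle

\section{Introduction}

The slow motion of a plane viscous drop $\Omega(t)$ under surface tension is described by
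\begin{equation}\label{SP}
\begin{aligned}
\Delta u=\nabla p\,,\qquad \dv u&=0&&\text{in }\Omega(t)\,,\\
(\nabla u+\nabla u^\top-pI)n=z_{ss}\,,\qquad V&=u\cdot n&&\text{on }\p\Omega(t)\,.
\end{aligned}
\end{equation}
Here $z(s)$ is an arclength parametrization of the boundary, $n$ is the outer unit normal, and $V$ is the normal velocity. Viscosity and surface tension equal one, and the ambient pressure is zero in every component of the exterior. The domain determines $u$ up to a rigid motion. Problem~\eqref{SP} is the standard model of viscous sintering. Its local theory for smooth domains is well developed, see e.g.\ \cite{EP06,GP97,Pr95,So99}, and many exact solutions are known \cite{Cr02a,CT98,Ho90,Ri92,Ri97}.

This theory ends when the boundary touches itself. Such \emph{splash singularities} were constructed for water waves in \cite{CCFGG13} and for viscous free surface flows in \cite{CCFGG19,CS19,GG26}. These works stop at the time of contact, or prolong the solution to an overlapping domain that no longer represents a fluid. What is known about the merging itself concerns separate drops placed in contact. The exact solutions of Hopper \cite{Ho90} and Richardson \cite{Ri92,Ri97} for touching discs have a neck of half-width $\sim\pi^{-1}t\log(1/t)$ and curvature of order $(t\log(1/t))^{-3}$. Eggers, Lister, and Stone \cite{ELS99} extended this law by formal asymptotics, assuming a negligible speed of approach. At a splash the two sides approach with positive speed, and they belong to the same drop, so that the neck has to carry a force. To our knowledge it has been open whether a solution of \eqref{SP} can be continued through such a contact. In this article we show that it can, and we determine the laws that replace Hopper's.

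We identify $\R^2$ with $\C$, write $z=x+iy$, and denote the unit disc by $\D$. The drop at the time of contact is
\begin{subequations}\label{ASS}
\begin{equation}\label{AS1}
\Omega_0=F(\D)\,,\qquad F\text{ holomorphic near }\ov\D\,,\qquad F'\neq0\text{ on }\ov\D\,,
\end{equation}
where $F$ is injective on $\ov\D$ except that it maps two boundary points to $0$. Near the origin we assume that $\Omega_0=\{y>h_1(x)\}\cup\{y<h_2(x)\}$ with
\begin{equation}\label{AS2}
h_j(0)=h_j'(0)=0\,,\qquad \kappa:=\tfrac12\big(h_1''(0)-h_2''(0)\big)>0\,.
\end{equation}
The complement of $\ov\Omega_0$ has two components $D_\pm$, labelled so that $\pm x>0$ on $D_\pm$ near the origin. Regarded as an immersed disc, $\Omega_0$ carries a smooth solution $u^0$ of the Stokes system in \eqref{SP}. Let $u^0_1$ and $u^0_2$ be its limits at the origin from above and from below. The last assumption is that the gap is closing:
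\begin{equation}\label{AS3}
v:=\im\,(u^0_2-u^0_1)>0\,.
\end{equation}
\end{subequations}

\begin{rem}
Solutions of \eqref{SP} have analytic boundaries at positive times \cite{EP06}, so \eqref{AS1} is the natural regularity at a splash. At a first self-contact one necessarily has $\kappa\geq0$ and $v\geq0$. Thus \eqref{AS2} and \eqref{AS3} only exclude the degenerate cases. Domains satisfying \eqref{ASS} are constructed in Section~\ref{S5}.
\end{rem}

Our main result is the following.

\begin{thm}\label{T1}
Assume \eqref{ASS}. There are $T>0$ and a smooth solution of \eqref{SP} on $(0,T]$ with the following properties.
\begin{itemize}
\item[\bf(i)] {\bf(Continuation)} Each $\Omega(t)$ is bounded by two disjoint analytic Jordan curves $\Gamma_\pm(t)$. As $t\to0$, we have $\Omega(t)\to\Omega_0$ in measure and $\Gamma_\pm(t)\to\p D_\pm$ in the Hausdorff distance. Away from the origin the boundaries converge smoothly, and the velocity on them converges smoothly to $u^0$, normalized by a suitable rigid motion.
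\item[\bf(ii)] {\bf(Width of the neck)} As $t\to0$,
\[
\tfrac12\dist\big(\Gamma_+(t),\Gamma_-(t)\big)\sim\sqrt{\frac{2vt}{\kappa\log(1/t)}}\,.
\]
\item[\bf(iii)] {\bf(Curvature)} As $t\to0$,
\[
\log\max_{\p\Omega(t)}|z_{ss}|\sim\pi\sqrt{\frac{2v}{\kappa\,t\log(1/t)}}\,.
\]
\end{itemize}
\end{thm}

We do not prove that this continuation is unique, and we do not treat the cases $\kappa=0$ or $v=0$.

The mechanism can be described heuristically as follows. A neck of half-width $\alpha$ resists the approach with a force of order $v/\log(1/\alpha)$. This force flattens the two sides as in a Hertz contact problem \cite{Jo85}, which leads to $\kappa\alpha^2\log(1/\alpha)=vt$. For related reductions of thin gaps to contact problems see \cite{HMO97}. The ends of the neck must then advance with the unbounded speed $\dot\alpha$. An end with radius of curvature $\rho$ moves with speed about $(2\pi)^{-1}\log(\alpha/\rho)$, a relation known from \cite{ELS99,JM92}. Hence $\rho$ is exponentially small. The main difficulty is to show that $\rho$ never vanishes. This is not automatic, since solutions of \eqref{SP} can pass through cusps \cite{Ri97}.

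The proof uses that the singularities of the Schwarz function of the boundary are transported by a holomorphic vector field. This structure underlies the exact solutions in \cite{CT98,Ho90,Ri92}; see also \cite{Cr02b}. We also use the classical relation between quadrature identities and the Bergman kernel \cite{AS76,Be05}. In our setting the force in the neck adds a source term to the transport equation. We control it in norms weighted by the time-dependent scale $|z|+\alpha(t)$, with constants that do not depend on the curvature. The curvature then obeys a scalar differential equation.

Section~\ref{S2} contains the complex formulation. In Section~\ref{S3} we analyze a fixed domain with a narrow neck. Theorem~\ref{T1} is proved in Section~\ref{S4}, and Section~\ref{S5} provides the example.

\section{The Complex Formulation}\label{S2}

We use the following local result. For a bounded domain with smooth boundary, \eqref{SP} has a smooth solution on a short time interval, unique up to rigid motions; see \cite{GP97} and also \cite{EP06,So99}. Its proof rests on the solvability of the Stokes traction problem modulo rigid motions and on the local structure of the linearized flow, so the number of boundary components plays no role. Consequently, a solution can be extended as long as its boundary is uniformly embedded, is bounded in every $C^k$, and moves with bounded velocity.

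Let $\p,\db$ be the Wirtinger derivatives, so that $b\cdot\nabla=b\p+\bar b\db$. Suppose that $\Omega$ is bounded by two smooth Jordan curves $\Gamma_\pm$. The traction $z_{ss}$ has zero resultant on each of them. Hence the Goursat representation
\[
2u=\phi-z\ov{\phi'}-\bar\psi\,,\qquad p=-2\re\phi'\,,
\]
holds with single-valued holomorphic functions $\phi,\psi$. The traction equals $-i\frac{\rd}{\rd s}(\phi+z\ov{\phi'}+\bar\psi)$, and $z_s=in$. We integrate the stress condition and add constants to $\phi$ and $\psi$ so that the two constants of integration are opposite. This gives $c\in\C$ with
\begin{equation}\label{BC}
\phi+z\ov{\phi'}+\bar\psi=-n\pm c\,,\qquad u=\phi+\tfrac12n\mp\tfrac12c\qquad\text{on }\Gamma_\pm\,.
\end{equation}
The constant $c$ measures the force transmitted between the two curves. Adding a rigid motion to $u$ adds it to $\phi$. We may therefore always require
\begin{equation}\label{norm}
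\phi(z_*)=0\,,\qquad\im\phi'(z_*)=0
\end{equation}
at a point $z_*\in\Omega_0$ fixed below. For $\Omega_0$ the same formulas hold with $c=0$, and we denote the corresponding function by $\phi^0$.

\begin{lemma}\label{L:S}
Consider a smooth doubly connected solution of \eqref{SP} for $t\geq t_0$. Let $\theta(t,z)$ be smooth and real with $\theta=\pm1$ near $\Gamma_\pm(t)$, and set $b:=\phi-\frac12\theta c$. Let $S(t_0)\in C^\infty(\ov{\Omega(t_0)})$ be holomorphic near the boundary and equal to $\bar z$ on it. Then there is a smooth family $S(t)$ with the same properties on $\Omega(t)$ such that $E:=\db S$ satisfies
\begin{equation}\label{TE}
\p_tE+\dv(bE)=\tfrac12(\bar c+c\,\p S)\,\db\theta-\tfrac12c\,E\,\p\theta\,.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{BC} we have $b=u-n/2$ on the boundary, so the characteristics of $b$ enter the moving domain transversally. We can thus solve
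\begin{equation}\label{TS}
\p_tS+b\cdot\nabla S+\phi'S=-\psi+\tfrac12\theta\bar c\,,\qquad S=\bar z\ \text{ on }\p\Omega(t)\,.
\end{equation}
The solution is continuous, and smooth on either side of the characteristic surface issuing from $\p\Omega(t_0)$. Applying $\db$ to \eqref{TS} gives \eqref{TE} there.

The function $W:=S-\bar z$ vanishes on the moving boundary, so there $\p_tW+b\cdot\nabla W=-\frac12\p_nW$. By \eqref{TS} and \eqref{BC} the left side equals $\bar n$. Hence $\db W=\frac12n\,\p_nW=-1$, that is, $E=0$ on the boundary. Near the boundary \eqref{TE} is homogeneous. So $E$ vanishes there, on both sides of the characteristic surface. By Morera's theorem $S$ is holomorphic across this surface for short times. Therefore $S$ is smooth and remains so.
\end{proof}

\section{Domains with a Narrow Neck}\label{S3}

In this section $\alpha>0$ is a small parameter, $B_R:=\{|z|<R\}$, and
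\[
L:=\log(1/\alpha)\,,\qquad r(z):=|z|+\alpha\,.
\]
Constants depend only on $\Omega_0$. The symbol $o(\cdot)$ refers to $\alpha\to0$ and is uniform over the domains considered.

Define $S_0(F(\zeta)):=\chi(|\zeta|)\ov{F(1/\bar\zeta)}$, where $\chi$ is a cutoff that equals $1$ near $1$ and has sufficiently small support. Then $S_0=\bar z$ on $\p\Omega_0$ and $E_0:=\db S_0\in C_c^\infty(\Omega_0)$. We fix $z_*\in\supp E_0$. Put
\[
D_\pm^\alpha:=D_\pm\setminus B_{\alpha/2}\,,\qquad Q_\alpha(\lambda):=\{z\,:\,\dist(z,D_+^\alpha\cup D_-^\alpha)\geq\lambda r(z)\}\,.
\]
We fix $\lambda\in(0,1/100)$ so small that, for small $\alpha$, we have $\supp E_0\subset Q_\alpha(10\lambda)$ and there are smooth real functions $\theta=\theta_\alpha$, depending smoothly on $\alpha$, with
\[
|\theta|\leq1\,,\qquad|\nabla\theta|\leq C/r\,,\qquad\theta=\pm1\ \text{ where }\dist(z,D_\pm^\alpha)\leq10\lambda r(z)\,.
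\]
We abbreviate $Q:=Q_\alpha(\lambda)$. Distinguishing whether or not $|z|\leq\alpha/4$, one finds for $\alpha'\leq\alpha$ that
\begin{equation}\label{nest}
Q_{\alpha'}(10\lambda)\subset Q_\alpha(2\lambda)\,,\qquad\theta_{\alpha'}=\theta_\alpha\ \text{ outside }Q_\alpha(2\lambda)\,.
\end{equation}

A pair $(\Omega,S)$ is called \emph{$\alpha$-admissible} if the following holds.
\begin{itemize}
\item[\bf(H1)] $\Omega$ is bounded by two smooth Jordan curves $\Gamma_\pm$ and differs from $\Omega_0$ only within distance $\alpha^{3/2}$ of $\p\Omega_0$. Each point of $\Gamma_\pm$ is within $\alpha^{3/2}$ of $\p D_\pm$, and within $\alpha^{7/4}$ if it lies outside $B_{3\alpha}$. Moreover, $|\dist(0,\Gamma_\pm)-\alpha|\leq\alpha/10$.
\item[\bf(H2)] $S\in C^\infty(\ov\Omega)$ equals $\bar z$ on $\p\Omega$. The function $E:=\db S$ is supported in $Q$, and $e:=E-E_0$ satisfies $\|e\|_2\leq\alpha^{15/8}$.
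\end{itemize}
No bound on the curvature of $\p\Omega$ is required.

Given such a pair, let $\Sigma:=\{|\re w|<\pi/2\}$ and let $f:\Sigma\to\Omega$ be a holomorphic covering map that sends the line $\re w=\pm\pi/2$ to $\Gamma_\pm$. Its period is denoted by $i\ell$. We write
\[
\tau:=\im w\,,\qquad\vr:=\alpha e^{|\tau|}\,.
\]
The Bergman kernel of $\Sigma$ is $K(w,w')=(4\pi)^{-1}\cos^{-2}\big((w+\bar w')/2\big)$. It also reproduces bounded holomorphic functions. For $G$ supported in $Q$ we set
\[
\cK[G](w):=\int_\Sigma K(w,w')\,\ov{G(f(w'))}\,f'(w')\,\rd A(w')\,.
\]
We apply Stokes' theorem to the products of $\ov{K(w,\cdot)}$ with $(S-\bar z)\circ f$ and with $\theta\circ f$. Since $\int_\R K(w,i\tau')\,\rd\tau'=1/\pi$, this yields
\begin{equation}\label{Berg}
f'=\cK[E]\,,\qquad\cK[\db\theta]=1/\pi\,.
\end{equation}

\begin{lemma}\label{L:f}
There is $d>0$ such that, for every $\alpha$-admissible pair, the following holds after a translation in $\tau$.
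\begin{itemize}
\item[\bf(a)] $\ell=2L+O(1)$. If $f(w)\in Q_\alpha(\lambda/2)$ and $|\tau|\leq\ell/2$, then $|\re w|\leq\pi/2-d$ and $|f'(w)|\asymp r(f(w))\asymp\vr$.
\item[\bf(b)] $f$ extends holomorphically to $\Sigma':=\{|\re w|<\pi/2+d/2\}$. There, for $|\tau|\leq\ell/2$,
\begin{align}
f(w)&=z_0+\sum_{k=1}^2\big(A_k(ie^{-iw})^k+B_k(-ie^{iw})^k\big)+\int_0^w\cK[e]+O(\vr^3)\,,\label{fine}\\
f(w)&=x_0+a\sin w+O(\vr^2+\alpha^{3/4}\vr)\,.\label{crude}
\end{align}
Here $x_0,a\in\R$ satisfy $|x_0\pm a\mp\alpha|\leq\alpha/9$, the numbers $A_1,B_1$ equal $a/2+O(\alpha^{7/4})$, and $A_2,B_2=O(\alpha^2)$.
\item[\bf(c)] Every sequence of such pairs with $\alpha\to0$ has a subsequence along which $f(\cdot+i\ell/2)$ converges in $C^\infty_{\rm loc}(\ov\Sigma)$ to a conformal map $f_0:\Sigma\to\Omega_0$. Moreover, $\im(A_2-B_2)=\kappa a^2/4+o(\alpha^2)$.
\item[\bf(d)] $\|\p S-1\|_{L_2(Q\cap\{R\leq r\leq2R\})}\leq C(R^2+\alpha^{3/4}R)$ for $R\geq\alpha$.
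\end{itemize}
\end{lemma}

By Cauchy's estimates, the error terms in (b) may be differentiated on $\ov\Sigma$.

\begin{proof}
{\bf(a)} The real part of $w=f^{-1}(z)$ is the harmonic function on $\Omega$ with boundary values $\pm\pi/2$. A point of $Q_\alpha(\lambda/2)$ has distance $\asymp r$ from each of the continua $\Gamma_\pm$. Beurling's estimate and Harnack's inequality give $|\re w|\leq\pi/2-d$ there, and the interior gradient estimate gives $|w'(z)|\leq C/r$.

Fix a small $r_0>0$ and consider the component of $\Omega\cap\{3\alpha<|z|<r_0\}$ that meets the positive imaginary axis. By (H1), on its boundary
\[
\big|\re w-(\tfrac\pi2-\arg z)\big|\leq C\big(|z|^{1/2}+(\alpha/|z|)^{1/2}\big)\cos\big(\tfrac12\arg z-\tfrac\pi4\big)\,.
\]
The right side is harmonic, so the inequality holds inside too. Hence
\[
|z\,w'(z)-i|\leq C\big(|z|^{1/2}+(\alpha/|z|)^{1/2}\big)
\]
at the points of $Q_\alpha(\lambda/2)$ in this component. The lower component is treated in the same way. We normalize $\im w=0$ at $z=0$ and integrate. This gives $|\tau|=\log(r/\alpha)+O(1)$ and $\ell=2L+O(1)$. Koebe's theorem then yields $|f'|\asymp r$.

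{\bf(b)} For $w\in\Sigma'$ and $w'\in f^{-1}(Q)$ we have $|K(w,w')|\leq Ce^{-|\tau-\tau'|}$. So $\cK[G]$ is holomorphic on $\Sigma'$, and the Cauchy--Schwarz inequality on boxes of unit height gives
\begin{equation}\label{KG}
|\cK[G]|\leq C\|G\|_2\,.
\end{equation}
By \eqref{Berg}, $f'=\cK[E_0]+\cK[e]$. The preimage of $\supp E_0$ lies within bounded distance of $i(\Z+\frac12)\ell$. We write $K=q/(\pi(1+q)^2)$ with $q=e^{\mp i(w+\bar w')}$ and expand in $q$. This gives \eqref{fine} with $|A_k|+|B_k|\leq C\alpha^k$.

By \eqref{KG}, the integral in \eqref{fine} is $O(\alpha^{15/8}(1+|\tau|))$. Also $z_0=O(\alpha)$, since $f$ has a zero with $\tau=0$. Applying (a) at the points $\pm i\Lambda\alpha$, with $\Lambda$ a large constant, shows $|A_1|,|B_1|\asymp\alpha$. A bounded translation in $\tau$ makes $|A_1|=|B_1|=:a/2$. For bounded $\tau$ we now have
\[
f(\pm\tfrac\pi2+i\tau)=z_0\pm(A_1e^\tau+B_1e^{-\tau})+O(\alpha^{15/8})\,.
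\]
When $|\tau|$ is a large constant, these points lie outside $B_{3\alpha}$. By (H1) their imaginary parts are $O(\alpha^{7/4})$ and their real parts have the sign $\pm$. Hence $z_0$, $A_1$, $B_1$ have imaginary parts $O(\alpha^{7/4})$, and $\re A_1,\re B_1>0$. This proves \eqref{crude} with $x_0=\re z_0$. The bound on $x_0\pm a$ follows from the last condition in (H1).

{\bf(c)} By (b), a subsequence converges locally uniformly on $\Sigma'$. The limit $f_0$ is nonconstant by (a), hence univalent on $\Sigma$. By (H1) it maps $\Sigma$ into $\Omega_0$ and $\p\Sigma$ into $\p\Omega_0$. By \eqref{crude} it tends to $0$ at both ends. So $f_0(\Sigma)=\Omega_0$.

We may assume that $A_ke^{k\ell/2}\to A_k^0$, where $A_1^0>0$. Passing to the limit in \eqref{fine} gives
\[
f_0(\tfrac\pi2+is)=A_1^0e^s+A_2^0e^{2s}+O(e^{3s})\qquad\text{as }s\to-\infty\,.
\]
This curve is the graph of $h_1$, so $\im A_2^0=\frac12h_1''(0)(A_1^0)^2$. Thus $\im A_2=h_1''(0)a^2/8+o(\alpha^2)$. In the same way $\im B_2=h_2''(0)a^2/8+o(\alpha^2)$.

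{\bf(d)} The function $Z:=(S-z)\circ f$ equals $-2i\im f$ on $\p\Sigma$, which is $O(\vr^2+\alpha^{3/4}\vr)$ by \eqref{crude}. By (H2), the $L_2$-norm of $\db Z=(E\circ f)\ov{f'}$ on a box of unit height obeys the same bound. We apply the Cauchy--Pompeiu formula on $\Sigma$ with the rapidly decaying kernel $e^{(w'-w)^2}/(w'-w)$. As the Beurling transform is bounded on $L_2$, we obtain the same bound for the $L_2$-norm of $\p Z$ on such boxes in $\{|\re w|\leq\pi/2-d\}$. This norm is conformally invariant, and (d) follows from (a).
\end{proof}

By \eqref{crude} and (c), we have $|f'|\asymp\vr$ on $\p\Sigma$ for $1/4\leq|\tau|\leq\ell/2$. We turn to the Stokes problem in $\Omega$.

\begin{lemma}\label{L:u}
For an $\alpha$-admissible pair, the solution of \eqref{BC}--\eqref{norm} has the following properties.
\begin{itemize}
\item[\bf(a)] $|\phi|+r|\phi'|\leq C$ on $Q$, and $|u|\leq C$ on $\p\Omega\setminus B_{2\alpha}$.
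\item[\bf(b)] $|c|\leq C/L$ and $\re c=-\dfrac{\pi v}{2L}(1+o(1))$. Along the subsequences in Lemma~\ref{L:f}\,(c), $(\phi\circ f)(\cdot+i\ell/2)\to\phi^0\circ f_0$ in $C^\infty_{\rm loc}(\ov\Sigma)$.
\item[\bf(c)] Let $z(\tau):=f(\frac\pi2+i\tau)$ and $\mathsf t:=z'/|z'|$. Then $\|\im\mathsf t\|_{L_1(-1,1)}\leq C\alpha^{2/3}$, and for $|\tau|\leq1/2$
\begin{equation}\label{Hil}
u(z(\tau))=\frac1{2\pi}\,{\rm p.v.}\!\int_{-1}^1\frac{\mathsf t(\tau')}{\tau'-\tau}\,\rd\tau'+R(\tau)\,.
\end{equation}
Here $\|R\|_{C^2}\leq C$, and $\im R=k+\pi^{-1}\tau\re c+O(\alpha^{2/3})$ in $C^2$ for some $k\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\varphi:=\phi\circ f$ and $\nu:=f'/|f'|$, so that $n=\pm\nu$ on $\Gamma_\pm$. By \eqref{BC}, the function $\bar\phi+S\phi'+\psi-\theta\bar c$ equals $-\bar n$ on $\p\Omega$. Its $\db$-derivative is $\ov{\phi'}+E\phi'-\bar c\,\db\theta$. Stokes' theorem, applied as in \eqref{Berg}, gives
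\begin{equation}\label{phi}
\varphi'=-\cN-\cK[E\phi']+\frac c\pi\,,\qquad\cN(w):=\frac12\sum_\pm\int_\R\big(K(w,\cdot)\,\nu\big)(\pm\tfrac\pi2+i\tau')\,\rd\tau'\,.
\end{equation}
If $\nu$ is replaced by $\nu_0:=\cos w/|\cos w|$, a direct integration gives $-\cN=1/(\pi\cos w)$. By \eqref{crude}, $|\nu-\nu_0|\leq C\min\{1,(\vr+\alpha^{3/4})\coth|\tau|\}$ on $\p\Sigma$. Hence
\begin{equation}\label{nu}
\int_\tau^{\tau+1}|\nu-\nu_0|\leq C\vr^{2/3}\,,\qquad\tau\in\R\,.
\end{equation}

Let $M:=1+\max_{\supp E_0}|\phi'|$, and let $M'$ be the supremum of $|\varphi'|$ on the inner strip $\{|\re w|\leq\pi/2-d\}$. Then $\cK[E_0\phi']=O(M\vr)$, and $\cK[e\phi']=O(\alpha^{7/8}M')$ by \eqref{KG}. So, on the inner strip and for $|\tau|\leq\ell/2$,
\begin{equation}\label{phi2}
\varphi'=\frac1{\pi\cos w}+\frac c\pi+O\big((M+\alpha^{1/5}M')\vr^{2/3}\big)\,.
\end{equation}
The integral of $\varphi'$ over a period vanishes. Thus $|c|L\leq C(M+\alpha^{1/5}M')$. Using \eqref{phi2} again, and then \eqref{norm}, we get
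\[
M'\leq CM\,,\qquad|c|\leq CM/L\,,\qquad|\varphi|\leq CM\ \text{ on the inner strip}.
\]
For $1/3\leq|\tau|\leq\ell/2$ all derivatives of $\nu$ are bounded on $\p\Sigma$. By \eqref{phi} and the Plemelj--Privalov theorem, $\varphi/M$ is therefore bounded in every $C^k$ up to the boundary for $1/2\leq|\tau|\leq\ell/2$.

Now take a sequence with $\alpha\to0$. Along a subsequence we have $1/M\to\mu\in[0,1]$, and $\varphi(\cdot+i\ell/2)/M$ converges to some $\varphi_\infty=\phi_\infty\circ f_0$. By \eqref{phi},
\[
\varphi_\infty'=-\mu\cN-\cK[E_0\phi_\infty']\,,
\]
where $\cN$ and $\cK$ are now formed with $f_0$. This identity is conformally invariant. Read on $\D$, it shows that $\phi_\infty\circ F$ is smooth on $\ov\D$. Reversing the derivation of \eqref{phi} with $S_0$ in place of $S$, we see that $\bar\phi_\infty+\bar z\phi_\infty'+\mu\bar n$ is the boundary value of a holomorphic function. So $\phi_\infty$ solves the Stokes problem on the immersed disc $\Omega_0$ with surface tension $\mu$. By uniqueness and \eqref{norm}, $\phi_\infty=\mu\phi^0$. The case $\mu=0$ is impossible, since then $\max_{\supp E_0}|\phi_\infty'|=1$. Hence $M\leq C$. This proves (a), the bound on $c$, and the convergence in (b).

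Next, integrate \eqref{phi2} between $\pm i\tau_1$, where $\tau_1=\ell/2-\Lambda$:
\[
\varphi(i\tau_1)-\varphi(-i\tau_1)=i+\frac{2ic\tau_1}\pi+O(e^{-2\Lambda/3})+o(1)\,.
\]
Let $\alpha\to0$ and then $\Lambda\to\infty$. Since $\phi^0=u^0-n/2$ on $\p\Omega_0$, the left side tends to $u_1^0-u_2^0+i$. Thus $2icL/\pi\to u_1^0-u_2^0$, and (b) follows from \eqref{AS3}.

For (c), the bound on $\im\mathsf t$ is \eqref{nu}. We split the double pole $\pi^{-1}(\pi-w-\bar w')^{-2}$ off the kernel $K$ and integrate \eqref{phi}. For $|\tau|<3/4$ and $\re w$ near $\pi/2$ this gives
\[
\varphi(w)=-\frac1{2\pi}\int_{-1}^1\frac{\nu(\frac\pi2+i\tau')}{\frac\pi2+i\tau'-w}\,\rd\tau'+R_1(w)\,,
\]
where $R_1$ is bounded and holomorphic across the line $\re w=\pi/2$. The Plemelj formula, \eqref{BC}, and $\mathsf t=i\nu$ yield \eqref{Hil} with $R=R_1-c/2$.

The function $\frac1{2\pi}\log\frac{1+\sin w}{1-\sin w}$ has derivative $1/(\pi\cos w)$. It has the same decomposition with $\nu_0$ in place of $\nu$ and a remainder $R_0$. On the line $\re w=\pi/2$ its imaginary part is $\frac12\operatorname{sign}\tau=-\frac12\im\nu_0$, so $R_0$ is real there. Finally, $R_1'-R_0'=c/\pi+O(\alpha^{2/3})$ by \eqref{phi} and \eqref{nu}. This proves (c).
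\end{proof}

It remains to describe the two ends of the neck, which we call the \emph{tips}. By \eqref{crude}, the function $\pm\re f(\pm\frac\pi2+i\tau)$ has a nondegenerate minimum at some $\tau_\pm=O(\alpha^{3/4})$. It is monotone on either side as long as $\vr\leq\vr_0$, for a small constant $\vr_0$. So these arcs of $\Gamma_\pm$ can be written as
\begin{equation}\label{tip}
z=X_\pm\pm\sigma^2+iY^\pm(\sigma)\,,\qquad Y^\pm(\sigma)=Y_0^\pm+Y_1^\pm\sigma+Y_2^\pm\sigma^2+\dots\,.
\end{equation}
For bounded $\tau$ we have $\sigma=\sqrt{2a}\,(\sinh(\tau/2)+O(\alpha^{3/4}))$ in every $C^k$. We set
\[
\delta_\pm:=Y_1^\pm/\sqrt{2\alpha}\,.
\]
The curvature at the tips is $1/(\alpha\delta_\pm^2)$, and a cusp corresponds to $\delta_\pm=0$.

\begin{lemma}\label{L:gap}
Let $f$ be an $i\ell$-periodic function with the properties (b) and (c) of Lemma~\ref{L:f}. Suppose that the function $\cK[e]$ in \eqref{fine} has the form
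\begin{equation}\label{Hertz}
\cK[e]=m/\pi+O(\alpha^{7/4}\vr)\,,\qquad m\in\R\,,\quad m=O(\alpha^2)\,,
\end{equation}
and that $0<\delta_\pm\leq\alpha^{9/8}$. Then
\begin{equation}\label{Y3}
m=-\tfrac\pi2\kappa a^2+o(\alpha^2)\,,\qquad Y_3^\pm=\tfrac23\kappa\sqrt{2a}\,(1+o(1))\,.
\end{equation}
The images of the two boundary lines are disjoint Jordan curves. They are uniformly embedded and bounded in every $C^k$ as long as $\alpha$ and $\delta_\pm$ are bounded from below. Their maximal curvature is $\asymp\alpha^{-1}(\min\delta_\pm)^{-2}$.
\end{lemma}

\begin{proof}
Let $\vr\leq\vr_0$. By \eqref{crude}, if $\tau$ corresponds to $\sigma$, then $-\sigma$ corresponds to $-\tau+O(\vr+\alpha^{3/4})$. Moreover, the $\tau$-derivative of $\im f$ on $\p\Sigma$ is $O(\vr(\vr+\alpha^{3/4}))$. So the odd part of $Y^\pm$ in $\sigma$ agrees with the odd part of $\im f$ in $\tau$ up to $o(\vr^2)+O(\vr^3)$. With $\epsilon:=\im(A_1-B_1)$, we get from \eqref{fine} and \eqref{Hertz}
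\[
\tfrac12\big(Y^\pm(\sigma)-Y^\pm(-\sigma)\big)=\pm\epsilon\sinh\tau+\tfrac14\kappa a^2\sinh2\tau+\frac m\pi\tau+o(\vr^2)+O(\vr^3)\,.
\]
For bounded $\tau$ this holds in every $C^k$. Differentiating at $\sigma=0$ and using $\delta_\pm=o(\alpha)$ gives
\[
\pm\epsilon+\tfrac12\kappa a^2+m/\pi=o(\alpha^2)
\]
for both signs. Hence $\epsilon=o(\alpha^2)$, the first relation in \eqref{Y3} holds, and
\begin{equation}\label{gap}
Y^\pm(\sigma)-Y^\pm(-\sigma)=\tfrac12\kappa a^2(\sinh2\tau-2\tau)+o(\vr^2)+O(\vr^3)\,.
\end{equation}
The third derivative at $\sigma=0$ gives the formula for $Y_3^\pm$.

For $0<\sigma\leq\eta\sqrt\alpha$, with $\eta$ a small constant, Taylor's formula bounds the left side of \eqref{gap} from below by $2Y_1^\pm\sigma+Y_3^\pm\sigma^3>0$. For larger $\sigma$ it is at least $\vr^2/C$, after decreasing $\vr_0$. For $\vr\geq\vr_0$ the curves are $C^k$-close to embedded arcs of $\p\Omega_0$. So they are embedded and disjoint.

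Finally, on $\p\Sigma$ we have $|f''|\leq C\vr$. By \eqref{crude}, $|f'|\asymp\alpha(\delta_\pm+|\tau-\tau_\pm|)$ for $|\tau|\leq1$, and $|f'|\asymp\vr$ otherwise. The remaining claims follow.
\end{proof}

\section{The Continuation Problem: Proof of Theorem~\ref{T1}}\label{S4}

For small $t>0$ we define the small increasing function $\alpha=\alpha(t)$ by
\begin{equation}\label{alpha}
\kappa\alpha^2L=vt\,,\qquad\text{so that}\qquad\dot\alpha=\frac v{\kappa\alpha(2L-1)}\,.
\end{equation}
We shall obtain the solution as a limit of solutions that start at small positive times. The required bounds are collected in the next result.

\begin{prop}\label{P1}
Assume \eqref{ASS}. There is $T>0$ such that for each $t_0\in(0,T)$ problem \eqref{SP} has a smooth solution on $[t_0,T]$ with the following properties. Each $\Omega(t)$ belongs to an $\alpha(t)$-admissible pair that satisfies \eqref{Hertz}, and
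\begin{equation}\label{H3}
e^{-2\pi\dot\alpha}\leq\delta_\pm\leq\alpha^{9/8}\,.
\end{equation}
Moreover, as $t\to0$ and uniformly in $t_0\leq t$,
\begin{equation}\label{ODE}
X_\pm=\pm\alpha(1+o(1))\,,\qquad\dot\delta_\pm=\frac\kappa\pi\log\frac1{\delta_\pm}-\kappa\dot\alpha+o(\dot\alpha)\,.
\end{equation}
\end{prop}

\begin{proof}
The argument has five steps. In each of them $T$ may be decreased, independently of $t_0$.\medskip

\noindent{\bf(i) Initial data.} In this step $\alpha=\alpha(t_0)$. Let $f_0:\Sigma\to\Omega_0$ be a conformal map that sends $\re w=\pm\pi/2$ to $\p D_\pm$. By \eqref{AS1} it is a convergent power series in $ie^{-iw}$ near the lower end, and in $-ie^{iw}$ near the upper end. The leading coefficients are positive. After a translation they have a common value $A$, and we define $\ell$ by $Ae^{-\ell/2}=\alpha/2$. Put $w_j:=w+i(j+\frac12)\ell$ and $m_0:=\pi(\alpha^{9/4}-\kappa\alpha^2/2)$. Define an entire function $H$ by
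\[
H(0)=0\,,\qquad H'(w)=\frac{m_0}\pi\Big(1-\frac\ell{\sqrt\pi}\sum_{j\in\Z}e^{w_j^2}\Big)\,.
\]
It has period $i\ell$. On vertical strips it satisfies $H=m_0w/\pi+O(\alpha^2L\vr^3)$ for $|\tau|\leq\ell/2$. We set
\[
f(w):=\sum_{j\in\Z}f_0(w_j)+H(w)\,.
\]
Then $f(\cdot+i\ell/2)=f_0+O(\alpha^2L)$ on compact sets. Moreover, \eqref{fine} holds with $m_0/\pi$ in place of $\cK[e]$ and with
\[
z_0=0\,,\qquad A_1=B_1=\alpha/2\,,\qquad\im(A_2-B_2)=\kappa\alpha^2/4\,.
\]
Consequently $\tau_\pm=O(\alpha)$ and $X_\pm=\pm\alpha+O(\alpha^2)$. The $\tau$-derivative of $\im f$ at the tips is $\kappa\alpha^2/2+m_0/\pi+O(\alpha^3)$. Hence $\delta_\pm\sim\alpha^{5/4}$, and \eqref{H3} holds strictly.

By Lemma~\ref{L:gap} and the argument principle, $f$ is a covering map of a smooth doubly connected domain $\Omega(t_0)$. Consider $0\leq\tau\leq\ell/2$ on $\p\Sigma$. There $f$ differs from $f_0(w-i\ell/2)$ by a horizontal shift of size $\alpha e^{-\tau}/2$, up to $O(\alpha^2L)$. The slope of $\p\Omega_0$ near the origin is $O(|z|)$. So this arc lies within $C\alpha^2L$ of $\p D_\pm$, and the same is true for $\tau\leq0$. In particular, (H1) holds.

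With $H_\pm(w):=\ov{H(\pm\pi-\bar w)}$ we define $S(t_0)$ by
\[
S(f(w)):=\sum_{j\in\Z}S_0(f_0(w_j))+\frac{1+\theta(f(w))}2H_+(w)+\frac{1-\theta(f(w))}2H_-(w)\,.
\]
Then $S=\bar z$ on the boundary. Since $H_+-H_-=2m_0+O(\alpha^2L\vr^3)$, we obtain
\begin{equation}\label{e0}
e(t_0)=m_0\db\theta+O(\alpha^2L)\quad\text{pointwise},\qquad\|e(t_0)\|_2\leq C\alpha^2L\,.
\end{equation}
The support of $E(t_0)$ lies within $C\alpha^2L$ of $Q_\alpha(10\lambda)$. Thus (H2) holds.

We solve \eqref{SP} from $\Omega(t_0)$ with the normalization \eqref{norm}. We define $S(t)$ by Lemma~\ref{L:S} with $\theta=\theta_{\alpha(t)}$. Let $[t_0,t_1)\subset[t_0,T]$ be the maximal interval on which the solution exists, is $\alpha(t)$-admissible, and satisfies \eqref{H3}. We now improve all these conditions on $[t_0,t_1)$.\medskip

\noindent{\bf(ii) Transport estimates.} Lemma~\ref{L:u} gives $|b|+r|\nabla b|\leq C$ on $Q$. By \eqref{TE}, the support of $E(t)$ consists of points carried by $b$ from $\supp E(t_0)$ or from $\supp\nabla\theta_{\alpha(s)}$, $s\leq t$. These points move by at most $Ct\leq C\alpha^2L$. By \eqref{nest},
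\begin{equation}\label{imp1}
\supp E(s)\subset Q_{\alpha(t)}(3\lambda/2)\,,\qquad t_0\leq s\leq t\,.
\end{equation}
Summing Lemma~\ref{L:f}\,(d) over dyadic $R$ gives $\|(1+|\p S|)\nabla\theta\|_2\leq C\sqrt L$. The energy estimate for \eqref{TE} therefore reads
\[
\frac{\rd}{\rd t}\|e\|_2\leq C\big(\alpha^{-1}\|e\|_2+1+|c|\sqrt L\big)\leq C\,.
\]
Together with \eqref{e0} this yields
\begin{equation}\label{imp2}
\|e\|_2\leq C\alpha^2L\,.
\end{equation}

Next, follow a boundary particle that lies outside $B_{5\alpha/2}$ at time $t$ backwards in time. By Lemma~\ref{L:u}\,(a) it stays outside $B_{2\alpha}$ and moves by at most $Ct$. So $\Gamma_\pm\setminus B_{5\alpha/2}$ is within $C\alpha^2L$ of $\p D_\pm$. By \eqref{crude}, the rest of $\Gamma_\pm$ is within $C\alpha^{7/4}$ of $\p D_\pm$. Points farther than $\alpha^{3/2}$ from $\p\Omega_0$ are thus never crossed by the boundary. This improves (H2) and all of (H1) except its last condition.\medskip

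\noindent{\bf(iii) The Hertz relation.} Define
\begin{equation}\label{m}
m(t):=m_0+\int_{t_0}^t\re c\,\rd s=-\tfrac\pi2\kappa\alpha^2(1+o(1))\,.
\end{equation}
The second equality follows from Lemma~\ref{L:u}\,(b) and \eqref{alpha}. We show that \eqref{Hertz} holds with this $m$.

Fix $t$, and let $\alpha,L,r,Q,\theta$ refer to this time. Let $\zeta$ be holomorphic near $Q$, with $|\zeta|+r|\zeta'|\leq r^{-2}$ on $Q$. For $s\leq t$ put $\vartheta:=\theta_{\alpha(s)}$. By \eqref{nest}, $\int\zeta\,\db\vartheta=\int\zeta\,\db\theta$. So \eqref{TE} and \eqref{imp1} give
\[
\frac{\rd}{\rd s}\int\zeta e=\re c\int\zeta\,\db\theta+\int\zeta'bE-\frac c2\int\zeta E\,\p\vartheta+\frac c2\int\zeta\,(\p S-1)\,\db\vartheta\,.
\]
Note that $|c(s)|\,\|\nabla\vartheta\|_2\leq C$ and $|c(s)|\leq C/L$. The second and third terms are therefore bounded by $C(1+\alpha^{-2}\|e(s)\|_2)\leq CL$. By Lemma~\ref{L:f}\,(d) at time $s$, the last term is bounded by
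\[
\frac CL\sum_{R\leq C\text{ dyadic}}\frac{R^2+\alpha^{3/4}R}{(R+\alpha)^2}\leq\frac{C\alpha^{-1/4}}L\,.
\]
We integrate in $s$ and use \eqref{e0} and $t\leq C\alpha^2L$. This gives
\begin{equation}\label{weak}
\int\zeta\,e(t)=m(t)\int\zeta\,\db\theta+O(\alpha^{7/4})\,.
\end{equation}

For $w\in\Sigma'$ with $|\tau|\leq\ell/2$ we have $\ov{\cK[G](w)}=\int\zeta_wG$, where
\[
\zeta_w(z):=\sum_{f(w')=z}\ov{K(w,w')}/f'(w')\,.
\]
Lemma~\ref{L:f}\,(a) gives $|\zeta_w|\leq C\vr r^{-2}$ on $Q_\alpha(\lambda/2)$, and so $r|\zeta_w'|\leq C\vr r^{-2}$ on $Q$. Now \eqref{weak} and \eqref{Berg} yield \eqref{Hertz}. Thus Lemma~\ref{L:gap} applies. Comparing \eqref{Y3} with \eqref{m}, we find
\begin{equation}\label{aa}
a=\alpha(1+o(1))\,.
\end{equation}

\noindent{\bf(iv) Motion of the tips.} We treat $\Gamma_+$ and drop the index $+$ from $X$, $Y$, and $\delta$. The curve $\Gamma_-$ follows by the rotation $z\mapsto-z$, which leaves $c$ and $v$ unchanged. Let $z(\tau)=x(\tau)+iy(\tau)$ be as in Lemma~\ref{L:u}\,(c).

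At the tip $n=1$, so $\dot X=\re u(z(\tau_+))$. With $s=\tau-\tau_+$, \eqref{crude} gives
\[
x'=as\big(1+o(1)+O(s)\big)\,,\qquad y'=a\delta(1+o(1))+O(\alpha^{7/4}s)\,.
\]
Hence \eqref{Hil} yields
\begin{equation}\label{Xdot}
\dot X=\frac1{2\pi}\int_{-1}^1\frac{x'(\tau)\,\rd\tau}{(\tau-\tau_+)|z'(\tau)|}+O(1)=\frac{1+o(1)}\pi\log\frac1\delta\,.
\end{equation}
In particular, $0<\dot X\leq C\dot\alpha$ by \eqref{H3}.

Next we compute $V|z'|=-\im(u\ov{z'})$ for $|\tau|\leq1/2$. Since $\mathsf t\,\ov{z'}$ is real, the singular integral in \eqref{Hil} contributes
\[
\frac1{2\pi}\int_{-1}^1\im\Big(\mathsf t(\tau')\,\frac{\ov{z'(\tau)}-\ov{z'(\tau')}}{\tau-\tau'}\Big)\rd\tau'\,.
\]
The difference quotient is $O(\alpha)$ and its imaginary part is $O(\alpha^{7/4})$, together with all $\tau$-derivatives. Since $\|\im\mathsf t\|_{L_1}\leq C\alpha^{2/3}$, the integral is $O(\alpha^{5/3})$ in $C^2$, however small $\delta$ is. With the contribution of $R$ we get
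\[
V|z'|=-x'(\tau)\Big(k+\frac{\re c}\pi\,\tau\Big)+O(\alpha^{5/3})\qquad\text{in }C^2\,.
\]
On the other hand, \eqref{tip} gives $V|z_\sigma|=\dot X\,\p_\sigma Y-2\sigma\,\p_tY$. We compare the coefficients of $\sigma^2$. As $x'\tau_\sigma=2\sigma$ and $\tau_\sigma(0)=\sqrt{2/a}\,(1+o(1))$, the constant $k$ drops out and
\[
3\dot XY_3-2\dot Y_1=-\frac{2\re c}\pi\sqrt{\frac2a}\,(1+o(1))+O(\alpha^{1/6})\,.
\]
We insert \eqref{Y3}, \eqref{aa}, and $\re c=-\pi\kappa\alpha\dot\alpha\,(1+o(1))$. Since $\delta\dot\alpha/\alpha=o(\dot\alpha)$, we arrive at
\begin{equation}\label{ddot}
\dot\delta=\kappa(\dot X-\dot\alpha)+o(\dot\alpha)\,.
\end{equation}
Integrating \eqref{ddot} gives $X=\alpha(1+o(1))$, because $\delta=o(\alpha)$. Together with \eqref{Xdot} this proves \eqref{ODE}. It also improves the last condition in (H1).\medskip

\noindent{\bf(v) Conclusion.} By \eqref{ODE}, we have $\dot\delta_\pm=-\kappa\dot\alpha(1+o(1))$ whenever $\delta_\pm\geq\frac12\alpha^{9/8}$. We have $\dot\delta_\pm=\kappa\dot\alpha(1+o(1))$ whenever $\delta_\pm\leq2e^{-2\pi\dot\alpha}$. The time derivatives of both bounds in \eqref{H3} are $o(\dot\alpha)$. So neither bound is attained on $[t_0,t_1]$.

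By \eqref{H3} and Lemma~\ref{L:gap}, the boundaries are uniformly smooth and embedded on $[t_0,t_1)$. The velocity is then bounded, by elliptic regularity and Lemma~\ref{L:u}\,(a). So the solution extends beyond $t_1$. All defining conditions of $[t_0,t_1)$ have been strictly improved, and hence $t_1=T$.
\end{proof}

\subsection*{Proof of Theorem~\ref{T1}}
Consider the solutions from Proposition~\ref{P1} and let $t_0\to0$. On compact subsets of $(0,T]$, both $\alpha$ and the lower bound in \eqref{H3} stay away from zero. By Lemma~\ref{L:gap} the boundaries are uniformly embedded and bounded in every $C^k$ there. Elliptic regularity and the equation $V=u\cdot n$ bound the velocities and all time derivatives. A subsequence therefore converges to a smooth solution on $(0,T]$. All estimates above are uniform in $t_0$ and pass to the limit.\medskip

\noindent{\bf(i) Continuation.} The covering maps are holomorphic and bounded on $\Sigma'$, so $\Gamma_\pm(t)$ are analytic. The convergence statements follow from (H1), Lemma~\ref{L:f}\,(b)--(c), Lemma~\ref{L:u}\,(b), and \eqref{BC}.\medskip

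\noindent{\bf(ii) Width of the neck.} By \eqref{crude} and \eqref{ODE}, $\dist(\Gamma_+,\Gamma_-)\sim2\alpha$. By \eqref{alpha}, $L\sim\frac12\log(1/t)$, and so
\[
\alpha\sim\sqrt{\frac{2vt}{\kappa\log(1/t)}}\,,\qquad\dot\alpha\sim\frac\alpha{2t}\,.
\]

\noindent{\bf(iii) Curvature.} Fix $\eta\in(0,1)$ and set
\[
\beta_1:=e^{-\pi(1+\eta)\dot\alpha}\,,\qquad\beta_2:=e^{-\pi(1-\eta)\dot\alpha}\,.
\]
Both have time derivative $o(1)$. For small $t$, \eqref{ODE} gives $\dot\delta_\pm\geq\kappa\eta\dot\alpha/2$ if $\delta_\pm\leq\beta_1$, and $\dot\delta_\pm\leq-\kappa\eta\dot\alpha/2$ if $\delta_\pm\geq\beta_2$. Since $0<\delta_\pm=o(\alpha)$, the function $\delta_\pm$ enters $[\beta_1,\beta_2]$ before time $2t_0$. It stays there up to a time that depends only on $\eta$. In the limit $t_0\to0$ we obtain $\log(1/\delta_\pm)\sim\pi\dot\alpha$. Lemma~\ref{L:gap} now gives
\[
\log\max_{\p\Omega(t)}|z_{ss}|\sim2\pi\dot\alpha\sim\pi\sqrt{\frac{2v}{\kappa\,t\log(1/t)}}\,.
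\]
This completes the proof.\qed

\section{An Example}\label{S5}

We finally verify that \eqref{ASS} can be satisfied. The idea is to join two bodies by a thin bar, whose contraction presses them together.

Let $G\subset\{y>0\}$ be a smooth, bounded, simply connected domain that is symmetric in $x$. Assume that $\p G$ meets the real axis only at $\pm2$, with nonzero curvature, and that
\[
G\cap\big([-1,1]\times[0,2]\big)=[-1,1]\times(1,2]\,.
\]
Join $G$ to its mirror image by the bar $(-\varepsilon,\varepsilon)\times[-1,1]$, and round off the four corners symmetrically on the scale $\varepsilon$. This gives an immersed disc $\Omega_\varepsilon$ with two contact points. Its Stokes velocity $u$, chosen with both symmetries, minimizes
\[
I(u):=\|D(u)\|_2^2-\int_{\p\Omega_\varepsilon}z_{ss}\cdot u\,\rd s
\]
among divergence-free fields. Here $D(u)$ is the symmetric gradient. Let $-i\beta$ be the mean of $u$ over $G$.

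The curvature vanishes along the straight part of the bar. On the boundary arc above it, $z_{ss}$ has integral $-2i$ and $L_{4/3}$-norm $O(\varepsilon^{-1/4})$. The part of $\Omega_\varepsilon$ enclosed by this arc is uniformly bi-Lipschitz equivalent to $G$. Korn's inequality and the trace embedding into $L_4$ give
\[
I(u)\geq\tfrac12\|D(u)\|_2^2-4\beta-C\varepsilon^{-1/2}\,.
\]

For an upper bound, let $g$ be smooth and odd with $g=1$ on $[1/2,\infty)$, and consider the field $\gamma\,(xg'(y)-ig(y))$ in the bar. Extend it by $\mp i\gamma$ to the two bodies. For this field $I\leq C\varepsilon\gamma^2-4\gamma$. Optimizing in $\gamma$ gives $I(u)\leq-1/(C\varepsilon)$. For small $\varepsilon$ it follows that
\[
\beta\geq1/(C\varepsilon)\,,\qquad\|D(u)\|_2\leq C\sqrt\beta\,.
\]
By Korn's inequality and local boundary regularity, $u=-i\beta+O(\sqrt\beta)$ on the upper side of the contact points. So the speed of approach is $2\beta+O(\sqrt\beta)>0$.

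This speed depends continuously on the immersed boundary in the smooth topology. We may therefore open one of the two contacts slightly and approximate the boundary by an analytic curve that retains a nondegenerate tangency near the other. After a rigid motion, the resulting domain satisfies \eqref{ASS}.

\begin{thebibliography}{99}

\bibitem{AS76} {\sc D.~Aharonov and H.~S. Shapiro}, {\em Domains on which analytic functions satisfy quadrature identities}, J. Analyse Math., 30 (1976), pp.~39--73.

\bibitem{Be05} {\sc S.~R. Bell}, {\em The Bergman kernel and quadrature domains in the plane}, in Quadrature Domains and Their Applications, Oper. Theory Adv. Appl. 156, Birkh\"auser, Basel, 2005.

\bibitem{CCFGG13} {\sc A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, and J.~G\'omez-Serrano}, {\em Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. (2), 178 (2013), pp.~1061--1134.

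\bibitem{CCFGG19} {\sc A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, and J.~G\'omez-Serrano}, {\em Splash singularities for the free boundary Navier--Stokes equations}, Ann. PDE, 5 (2019), Paper No.~12.

\bibitem{CS19} {\sc D.~Coutand and S.~Shkoller}, {\em On the splash singularity for the free-surface of a Navier--Stokes fluid}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire, 36 (2019), pp.~475--503.

\bibitem{Cr02a} {\sc D.~Crowdy}, {\em Exact solutions for the viscous sintering of multiply-connected fluid domains}, J. Engrg. Math., 42 (2002), pp.~225--242.

\bibitem{Cr02b} {\sc D.~Crowdy}, {\em On a class of geometry-driven free boundary problems}, SIAM J. Appl. Math., 62 (2002), pp.~945--964.

\bibitem{CT98} {\sc D.~Crowdy and S.~Tanveer}, {\em A theory of exact solutions for annular viscous blobs}, J. Nonlinear Sci., 8 (1998), pp.~375--400.

\bibitem{ELS99} {\sc J.~Eggers, J.~R. Lister, and H.~A. Stone}, {\em Coalescence of liquid drops}, J. Fluid Mech., 401 (1999), pp.~293--310.

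\bibitem{EP06} {\sc J.~Escher and G.~Prokert}, {\em Analyticity of solutions to nonlinear parabolic equations on manifolds and an application to Stokes flow}, J. Math. Fluid Mech., 8 (2006), pp.~1--35.

\bibitem{GG26} {\sc Y.~Giga and Z.~Gu}, {\em On existence of a collapsed bubble with surface tension in viscous incompressible fluid}, arXiv:2606.31266.

\bibitem{GP97} {\sc M.~G\"unther and G.~Prokert}, {\em Existence results for the quasistationary motion of a free capillary liquid drop}, Z. Anal. Anwend., 16 (1997), pp.~311--348.

\bibitem{Ho90} {\sc R.~W. Hopper}, {\em Plane Stokes flow driven by capillarity on a free surface}, J. Fluid Mech., 213 (1990), pp.~349--375.

\bibitem{HMO97} {\sc S.~D. Howison, J.~D. Morgan, and J.~R. Ockendon}, {\em A class of codimension-two free boundary problems}, SIAM Rev., 39 (1997), pp.~221--253.

\bibitem{JM92} {\sc J.-T. Jeong and H.~K. Moffatt}, {\em Free-surface cusps associated with flow at low Reynolds number}, J. Fluid Mech., 241 (1992), pp.~1--22.

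\bibitem{Jo85} {\sc K.~L. Johnson}, {\em Contact Mechanics}, Cambridge University Press, Cambridge, 1985.

\bibitem{Pr95} {\sc G.~Prokert}, {\em On the existence of solutions in plane quasistationary Stokes flow driven by surface tension}, European J. Appl. Math., 6 (1995).

\bibitem{Ri92} {\sc S.~Richardson}, {\em Two-dimensional slow viscous flows with time-dependent free boundaries driven by surface tension}, European J. Appl. Math., 3 (1992), pp.~193--207.

\bibitem{Ri97} {\sc S.~Richardson}, {\em Two-dimensional Stokes flows with time-dependent free boundaries driven by surface tension}, European J. Appl. Math., 8 (1997), pp.~311--329.

\bibitem{So99} {\sc V.~A. Solonnikov}, {\em On the justification of the quasistationary approximation in the problem of motion of a viscous capillary drop}, Interfaces Free Bound., 1 (1999), pp.~125--173.

\end{thebibliography}

\end{document}
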